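\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Kt}{\widetilde{K}}
\newcommand{\ph}{\hat{p}}
\newcommand{\rhoh}{\hat{\rho}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\ave}{\operatorname{ave}}

\begin{document}

\title[Imputation and the mixing of Potts dynamics]{Imputation, coalescence, and
the mixing of Potts dynamics away from criticality}
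\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We turn the imputation step of the perfect sampler of Fill, Machida, Murdoch, and
Rosenthal (2000) into an entropy inequality.  It shows that the Swendsen--Wang
dynamics for the Ising model on a torus of any dimension mixes in polylogarithmic time
at every noncritical temperature.  Using the same bounding processes, we prove a
uniform logarithmic Sobolev inequality, and optimal mixing of the Glauber dynamics,
for the Potts model throughout its high-temperature phase, in every dimension and for
every number of colors.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Two Markov chains are in standard use for simulating the ferromagnetic Potts model:\
the Glauber dynamics, which resamples one randomly chosen spin at each step, and the
cluster dynamics of Swendsen and Wang~\cite{SW} (SW).  We consider them on the torus
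$(\ZZ/n\ZZ)^d$, where $d \geq 2$ and $n \geq 3$, with $q \geq 2$ colors and inverse
temperature $\beta > 0$.  It has long been expected that the Glauber dynamics mixes in
order $n^d \log n$ steps whenever~$\beta$ is below the critical value~$\beta_c$, and
that SW needs only logarithmically many steps whenever $\beta \neq \beta_c$.
(At~$\beta_c$, SW can be exponentially slow; see Borgs, Chayes, and
Tetali~\cite{BCT}.)

The usual route to such bounds is \emph{strong spatial mixing}, a decay of correlations
that holds under all boundary conditions and right up to the boundary.  See Stroock and
Zegarli\'nski~\cite{SZ} and Martinelli and Olivieri~\cite{MO} for the Glauber dynamics,
and Blanca et al.~\cite{BCPSV} for SW.  Strong spatial mixing is known for all
$\beta < \beta_c$ when $d = 2$ (see \cite{MOS,Alexander,BD}) and when $q = 2$ (Ding,
Song, and Sun~\cite{DSS}).  In the plane, duality also gives access to SW at low
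temperature~\cite{BCPSV}.  For $d \geq 3$ this leaves two gaps.  When $q \geq 3$, strong
spatial mixing is not known up to~$\beta_c$.  When $\beta > \beta_c$ it is false, and
there is no duality to fall back on.

A weaker property is available much more widely.  Let~$\psi(r)$ be the difference
between the wired and free random-cluster probabilities that the central edge of a box
of radius~$r$ is open.  \emph{Weak spatial mixing\/} is the statement that, for some
$C, c > 0$,
\begin{equation}
\label{wsm}
\psi(r) \leq C e^{-cr} \quad \mbox{for all $r$.}
\end{equation}
It holds for all~$q$ and~$d$ when $\beta < \beta_c$ (Duminil-Copin, Raoufi, and
Tassion~\cite{DRT}), and for $q = 2$ when $\beta > \beta_c$ (Duminil-Copin, Goswami, and
Raoufi~\cite{DGR}).  Building on~\cite{MO} and on Harel and Spinka~\cite{HS}, Gheissari
and Sinclair~\cite{GS} showed that weak spatial mixing gives optimal mixing of the
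single-edge random-cluster dynamics, which is monotone.  The Potts chains are not
monotone in general, and the comparison theorem of Ullrich~\cite{Ullrich} transfers this
result to SW only as a bound polynomial in~$n$.  The bound of Guo and Jerrum~\cite{GJ}
for $q = 2$ is polynomial as well.  To our knowledge, no subpolynomial bound for SW was
known throughout either gap, and optimal mixing of the Glauber dynamics was open in the
first.

Here are our results.  Mixing times refer to total variation distance~$1/4$ from the
worst initial state.  Constants $C, c > 0$ depend only on $(d, q, \beta)$ and may change
from line to line.

\begin{theorem}
\label{swthm}
If \eqref{wsm} holds, then SW on $(\ZZ/n\ZZ)^d$ has mixing time at most
$C (\log n)^{2d + 3}$.  In particular, this is so for the Ising model in every dimension
and at every $\beta \neq \beta_c$.
\end{theorem}

\begin{theorem}
\label{highthm}
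Let $q \geq 2$, $d \geq 2$, and $\beta < \beta_c$.  The Potts measure~$\mu$ on
$(\ZZ/n\ZZ)^d$ satisfies
\begin{equation}
\label{at}
\Ent_\mu f \leq C \sum_v \mu(\Ent_v f) \quad \mbox{for all $f \geq 0$,}
\end{equation}
where $\Ent_\mu f := \mu(f \log f) - \mu(f) \log \mu(f)$ and $\Ent_v$ is the same
functional given all spins but the one at~$v$.  The Glauber dynamics has mixing time at
most $C n^d \log n$, and SW has mixing time at most $C \log n$.
\end{theorem}

Our starting point is the extension by Fill, Machida, Murdoch, and
Rosenthal~\cite{FMMR} of Fill's sampler~\cite{Fill}.  Their algorithm first generates a
trajectory backward in time.  It then \emph{imputes\/} the driving variables that would
have produced that trajectory, and uses bounding processes to see whether these
variables force coalescence.  We apply this scheme to a trajectory of the \emph{wrong\/}
chain.

\begin{construction}
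\label{constr}
Let~$\pi$ be the random-cluster measure and~$\rho$ any other law on edge
configurations.  Draw $X_T \sim \rho$ and run a Gibbs sampler \emph{for~$\rho$\/}
backward to time~$0$.  Impute driving variables~$U$ for the path $(X_0, \ldots, X_T)$ as
though it came from a random-cluster dynamics.  Use~$U$ to drive the heat-bath chain
for~$\pi$ forward from an independent $Y_0 \sim \pi$, obtaining~$Y_T$.  Finally, test
for coalescence separately at each edge, by bounding processes in a box of radius~$r$
around that edge.
\end{construction}

The reason this helps is as follows.  Suppose that one step of SW removes only a little
of the relative entropy of~$\rho$ with respect to~$\pi$.  We will show that~$U$ is then
nearly uniform, in the sense of relative entropy.  This has two consequences:\ the law
of~$Y_T$ is close to~$\pi$, and coalescence occurs at nearly every edge, so that~$X_T$
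nearly equals~$Y_T$.  Thus~$\rho$ had little relative entropy to begin with.

\begin{remark}
(a)~Since the single-spin conditional probabilities are bounded below, \eqref{at} is
equivalent to a logarithmic Sobolev inequality with constant independent of~$n$.  The
order $n^d \log n$ is optimal, by Hayes and Sinclair~\cite{HaS}.

(b)~We do not claim that the exponent in Theorem~\ref{swthm} is sharp.  For
$\beta > \beta_c$ we fall short of the expected order $\log n$.

(c)~Coupling the Gibbs samplers of two different measures is a device used by
Marton~\cite{Marton} under Dobrushin-type conditions.  Imputation lets us replace those
conditions by coalescence.

(d)~The inequality that comes from Construction~\ref{constr} has a small additive error.
For Theorem~\ref{highthm} we avoid that error by building a strictly local coalescing
transition rule and applying to it an argument of Caputo, M\"unch, and Salez~\cite{CMS}
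(see also Caputo and Salez~\cite{CS}).
\end{remark}

Section~\ref{entropy} treats imputation in a general setting.  Section~\ref{details}
carries out Construction~\ref{constr} and proves Theorem~\ref{swthm}, and
Section~\ref{high} proves Theorem~\ref{highthm}.  In Section~\ref{compare} we compare
the two arguments.

\section{Relative entropy of imputed randomness}
\label{entropy}

Write $D(\cdot \| \cdot)$ for relative entropy, $\Lc$ for law, $\Leb$ for the uniform law
on a unit cube, and $\Ber(\theta)$ for the law of independent bits with means~$\theta_e$.
We use freely the chain rule, data processing, and convexity of~$D$.  Convexity implies
that extra conditioning in the first argument can only increase the mean of~$D$.

We need two more standard facts.  First, if~$\nu$ is a product measure and~$R$ is a
random set containing each coordinate with probability at most~$\alpha$, then Shearer's
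inequality for the marginals on~$R$ reads
\begin{equation}
\label{shearer}
\EE\, D(\lambda_R \| \nu_R) \leq \alpha D(\lambda \| \nu).
\end{equation}
In particular $\sum_i D(\lambda_i \| \nu_i) \leq D(\lambda \| \nu)$.  Second, $D$
dominates the squared Hellinger distance, so that for any event~$B$
\begin{equation}
\label{rare}
Q(B) \leq 2 P(B) + 2 D(Q \| P).
\end{equation}

Our transition rule for a bit is always the same.  Given a \emph{threshold\/}
$\theta \in (0,1)$ and a driving variable $u \in [0,1]$, the new bit is
$1\{u \leq \theta\}$.  To \emph{impute\/}~$u$ from an observed bit is to draw it
uniformly from $[0, \theta]$ if the bit is~$1$, and uniformly from $(\theta, 1]$ if the
bit is~$0$.  Several bits are imputed independently.  If the observed vector has
law~$\lambda$, then the imputed vector has density $\lambda(z) / \Ber(\theta)(z)$ on the
cell of the cube that produces~$z$.  Its relative entropy with respect to~$\Leb$ is
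therefore exactly $D(\lambda \| \Ber(\theta))$.  The chain rule and convexity now give

\begin{lemma}
\label{implemma}
For $t = 1, \ldots, T$ let $Z_t$ be a random vector of bits indexed by a finite
set~$F_t$.  Let~$\Gc_{t-1}$ be a $\sigma$-field containing all information from earlier
steps, and let~$U_t$ be imputed from~$Z_t$, using fresh randomness and
$\Gc_{t-1}$-measurable thresholds~$\theta_t$.  Then, for any fixed sets
$A_t \subseteq F_t$,
$$
D\bigl(\Lc(U_1(A_1), \ldots, U_T(A_T)) \,\big\|\, \Leb\bigr) \leq
\sum_{t=1}^T \EE\, D\bigl(\Lc(Z_t(A_t) \mid \Gc_{t-1}) \,\big\|\,
\Ber(\theta_t(A_t))\bigr).
$$
\end{lemma}

SW sees an edge only through the indicator that its endpoints have equal colors.  The
next lemma shows that this costs at most a factor~$q$.

\begin{lemma}
\label{erasure}
Let $0 < p < 1$ and let~$Z$ be a random vector of bits.  Let $\xi \sim \Ber(s)$ be
independent of~$Z$, where $1/q \leq s_e \leq 1$.  Put $S_e := \max(Z_e, \xi_e)$ and
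$\theta_e := p s_e / (p s_e + 1 - p)$.  Then
$$
D(\Lc(Z) \| \Ber(\theta)) \leq q\, \EE\, D(\Lc(Z \mid S) \| \Ber(pS)).
$$
\end{lemma}

\begin{proof}
Call the left side~$D_0$.  Build~$S'$ in the same way from $Z' \sim \Ber(\theta)$.  By
Bayes' rule, $\Lc(Z' \mid S') = \Ber(pS')$.  The chain rule, applied in both orders,
gives
$$
D_0 = D(\Lc(S) \| \Lc(S')) + \EE\, D(\Lc(Z \mid S) \| \Ber(pS)).
$$
Realize~$\xi_e$ as the maximum of two independent bits, the first having mean~$1/q$, and
let~$R$ be the set where the first bit vanishes.  Then~$S$ is a randomized function of
$(R, Z_R)$.  By data processing and~\eqref{shearer}, the first term on the right is at
most $(1 - 1/q) D_0$.
\end{proof}

\section{Details for Construction~\ref{constr}}
\label{details}

\subsection{The ingredients}
\label{ingredients}

For background on the random-cluster model we refer to Grimmett~\cite{Grimmett}.
\medskip

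\emph{The three measures:\/}\ Let $(V, E)$ be the torus, $N := |E| = d n^d$, and
$$
p := 1 - e^{-\beta}, \qquad \ph := \frac{p}{p + q(1-p)} < p.
$$
Let~$\Omega$ be the set of pairs $(\sigma, \omega) \in \{1, \ldots, q\}^V \times
\{0,1\}^E$ such that~$\sigma$ is constant on each open cluster of~$\omega$.  The
Edwards--Sokal measure~$\nu$ on~$\Omega$ is proportional to
$p^{|\omega|} (1-p)^{N - |\omega|}$.  Its marginals are the Potts measure~$\mu$ and the
random-cluster measure~$\pi$.  Given~$\omega$, the clusters have independent uniform
colors.  Given~$\sigma$, the edges have law $\Ber(pS)$, where
$S_e := 1\{\sigma_x = \sigma_y\}$ for $e = xy$.  A step of SW samples from these two
conditional laws in turn.
\medskip

\emph{The entropy loss:\/}\ For a law~$\rho$ on $\{0,1\}^E$ put
$\rhoh(\sigma, \omega) := \rho(\omega) \nu(\sigma \mid \omega)$ and
$$
\Delta(\rho) := \EE_{\rhoh}\, D(\Lc(\omega \mid \sigma) \| \Ber(pS)).
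$$
By the chain rule, the spin marginal of~$\rhoh$ has relative entropy
$D(\rho \| \pi) - \Delta(\rho)$ with respect to~$\mu$.  So the next edge law~$\rho'$
produced by SW satisfies
\begin{equation}
\label{loss}
D(\rho' \| \pi) \leq D(\rho \| \pi) - \Delta(\rho).
\end{equation}

\emph{Boxes and thresholds:\/}\ Each edge~$e$ leads from a \emph{base\/} vertex in a
positive coordinate direction.  The \emph{box\/} $\Lambda_r(e)$ is the subgraph induced
on the vertices within sup-distance $r \geq 2$ of the base.  Its boundary
$\partial \Lambda_r(e)$ consists of the vertices at distance exactly~$r$, and its other
vertices are \emph{interior}.  On the torus we always take $2r + 2 \leq n$, so that
boxes are copies of those in~$\ZZ^d$.

For an edge $e = xy$ of a box~$\Lambda$, consider open paths in
$\Lambda \setminus \{e\}$.  Put $\theta^0_\Lambda(e, \omega) := p$ if such a path joins
$x$ to~$y$.  Put $\theta^1_\Lambda(e, \omega) := p$ if such a path joins $x$ to~$y$ or if
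both $x$ and~$y$ are joined to~$\partial \Lambda$.  In all other cases the thresholds
equal~$\ph$.  These are the conditional probabilities that~$e$ is open under the free
and wired measures $\pi^0_\Lambda$ and~$\pi^1_\Lambda$, and they increase with~$\omega$.
If $\theta^\pi$ is the conditional probability under~$\pi$ and
$e \in \Lambda' \subseteq \Lambda$, then
\begin{equation}
\label{nested}
\theta^0_{\Lambda'} \leq \theta^0_\Lambda \leq \theta^\pi \leq \theta^1_\Lambda \leq
\theta^1_{\Lambda'}.
\end{equation}
Call~$e$ \emph{$r$-decided\/} in~$\omega$ if its two thresholds for the box
$\Lambda_r(e)$ agree.
\medskip

\emph{The equilibrium input:\/}\ In this notation,
$\psi(r) = \pi^1_{\Lambda_r(e)}(\omega_e = 1) - \pi^0_{\Lambda_r(e)}(\omega_e = 1)$.
For $\beta < \beta_c$ it is proved in~\cite{DRT} that, under the wired measure on a box
of radius~$r$, the center is joined to the boundary with probability at most~$e^{-cr}$.
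Using boxes centered at either endpoint of~$e$, we get
\begin{equation}
\label{sharp}
\pi^1_{\Lambda_r(e)}\bigl(\mbox{an endpoint of $e$ is joined to
$\partial \Lambda_r(e)$}\bigr) \leq C e^{-cr}.
\end{equation}
The left side bounds~$\psi(r)$, by the usual coupling that explores the cluster of the
boundary, so \eqref{wsm} holds.  For $q = 2$, $d \geq 3$, and $\beta > \beta_c$,
\eqref{wsm} is the exponential mixing theorem of~\cite{DGR}.  For $d = 2$ and
$\beta > \beta_c$ it follows from the subcritical case by duality~\cite{BD}.  We
assume~\eqref{wsm} from now on.

\subsection{Bounding processes}
\label{bounding}

Fix an order on the edges of a box~$\Lambda$.  A \emph{sweep\/} updates each edge once,
in that order.  The \emph{lower process\/}~$W^0$ starts with all edges closed and uses
the thresholds~$\theta^0_\Lambda$.  The \emph{upper process\/}~$W^1$ starts with all
edges open and uses~$\theta^1_\Lambda$, with the same driving variables.

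Suppose another process~$\omega$ updates the edges of~$\Lambda$ in this order, with these
driving variables, and with thresholds between $\theta^0_\Lambda(e, \omega)$ and
$\theta^1_\Lambda(e, \omega)$.  Then by induction
\begin{equation}
\label{squeeze}
W^0 \leq \omega \leq W^1 \quad \mbox{on $\Lambda$ at all times,}
\end{equation}
whatever happens outside~$\Lambda$.  Each half of~\eqref{squeeze} needs only the
corresponding bound on the thresholds.

Let $a(t, r)$ be the probability, for independent uniform driving variables, that the
bounding processes of $\Lambda_r(e) \subset \ZZ^d$ disagree at~$e$ after~$t$ sweeps,
maximized over orders.  By~\eqref{nested} and~\eqref{squeeze} it decreases in both
arguments.  The following lemma is the argument of Martinelli and Olivieri~\cite{MO},
adapted to the random-cluster model in~\cite{HS,GS}.  We include a proof because we need
deterministic sweeps.

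\begin{lemma}
\label{MOlemma}
We have $a(r, r) \leq C e^{-cr}$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}
\label{recursion}
a(2t, 2r) \leq \psi(r) + d (3r)^d\, a(t, r)^2.
\end{equation}
Run the bounding processes $W^0, W^1$ of $\Lambda_{2r}(e)$, and let~$G$ be the event that
they agree on $\Lambda := \Lambda_r(e)$ after~$t$ sweeps.  Each $f \in \Lambda$ has
$\Lambda_r(f) \subseteq \Lambda_{2r}(e)$, so $P(G^c) \leq d (3r)^d a(t, r)$.  Given the
first~$t$ sweeps, a final disagreement at~$e$ has probability at most $a(t, r)$.  This
accounts for the second term.

For the first term, run alongside them the wired chain on $\Lambda_{2r}(e)$ from an
independent stationary start, and let~$\zeta$ be its restriction to~$\Lambda$ after~$t$
sweeps.  The law of~$\zeta$ lies stochastically between $\pi^0_\Lambda$
and~$\pi^1_\Lambda$.  Start the free and wired chains $Z^0 \leq Z^1$ on~$\Lambda$
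from~$\zeta$, and drive them by the last~$t$ sweeps.  On~$G$ we have $W^0 = W^1 = \zeta$
on~$\Lambda$ at the halfway time, and hence $Z^0 \leq W^0 \leq W^1 \leq Z^1$ thereafter.
By monotonicity, $P(Z^1_e = 1) - P(Z^0_e = 1) \leq \psi(r)$ at the end.  This
proves~\eqref{recursion}.

Now put $r_k := 2^k r_0$ and $\varepsilon_k := e^{-2^k} / (2d (6 r_k)^d)$, so that
$d (3 r_k)^d \varepsilon_k^2 = \varepsilon_{k+1} / 2$.  By~\eqref{wsm} we can fix~$r_0$ so
large that $\psi(r_k) \leq \varepsilon_{k+1} / 2$ for all $k \geq 0$.  Each bounding
process converges to its stationary law, so $a(t, r_0) \to \psi(r_0) < \varepsilon_0$.
Fix~$t_0$ with $a(t_0, r_0) \leq \varepsilon_0$.  Then \eqref{recursion} gives
$a(2^k t_0, 2^k r_0) \leq \varepsilon_k$ for all~$k$, and monotonicity of~$a$ finishes
the proof.
\end{proof}

\subsection{Imputation}
\label{imputation}

Fix~$r$ and a law~$\rho$ of full support, and abbreviate $\Delta := \Delta(\rho)$.  By
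greedy coloring, partition~$E$ into $m \leq C r^d$ \emph{classes\/} so that no box of
radius~$r$ contains two edges of one class.

Let~$F$ be a class and write $\eta := \omega_{E \setminus F}$.  For $e \in F$ define
\begin{equation}
\label{thetadef}
s_e(\eta) := \rhoh(S_e = 1 \mid \eta,\ \omega_e = 0), \qquad
\theta_e(\eta) := \frac{p\, s_e(\eta)}{p\, s_e(\eta) + 1 - p}.
\end{equation}
Given~$\omega$, two vertices have equal colors with probability $1$ or~$1/q$.  Hence
$1/q \leq s_e \leq 1$ and $\ph \leq \theta_e \leq p$.

Let~$\Lambda$ be any box of radius~$r$ containing~$e$.  All its other edges are recorded
in~$\eta$.  If $\theta^0_\Lambda = p$, the endpoints of~$e$ are joined without~$e$, and
$s_e = 1$.  If $\theta^1_\Lambda = \ph$, they cannot be joined in the torus without~$e$,
and $s_e = 1/q$.  Thus
\begin{equation}
\label{between}
\theta^0_\Lambda(e, \omega) \leq \theta_e(\eta) \leq \theta^1_\Lambda(e, \omega).
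\end{equation}
We will impute with the thresholds~\eqref{thetadef}.  Their cost is controlled as
follows, all laws and expectations being under~$\rhoh$.

\begin{lemma}
\label{cost}
Put $\kappa(e) := \EE\, D(\Lc(\omega_e \mid \eta) \| \Ber(\theta_e))$.  For each
class~$F$,
\begin{align}
\label{cost1}
\sum_{e \in F} \kappa(e) &\leq q \Delta, \\
\label{cost2}
\EE\, D(\Lc(\omega_F \mid \eta) \| \Ber(\theta_F)) &\leq q \Delta + C \sum_{e \in F}
\rho(\mbox{\rm $e$ is not $r$-decided}).
\end{align}
\end{lemma}

\begin{proof}
Let~$A$ be either a single edge of~$F$ or the set of all $r$-decided edges of~$F$.  The
latter set is a function of~$\eta$.  We claim that, given~$\eta$, the pair
$(\omega_A, S_A)$ has the law of the pair $(Z, S)$ in Lemma~\ref{erasure}.

For a single edge this is the definition of~$s_e$.  For the decided edges, condition on
all of~$\omega$.  If $\omega_e = 1$, or if both thresholds of~$e$ equal~$p$, then
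$S_e = 1$.  Otherwise~$e$ is closed, its endpoints lie in different clusters, and one of
these clusters is contained in the interior of~$\Lambda_r(e)$.  No other edge of~$F$
touches that cluster.  So the variables~$S_e$ of this last kind are independent bits of
mean~$1/q$, and the claim follows.

By Lemma~\ref{erasure} and convexity,
\begin{equation}
\label{viaS}
\EE\, D(\Lc(\omega_A \mid \eta) \| \Ber(\theta_A)) \leq
q\, \EE\, D(\Lc(\omega_A \mid \eta, \sigma) \| \Ber(p S_A)).
\end{equation}
The chain rule gives $\EE\, D(\Lc(\omega_F \mid \eta, \sigma) \| \Ber(p S_F)) \leq \Delta$.
Summing~\eqref{viaS} over single edges and using~\eqref{shearer}, we
obtain~\eqref{cost1}.  When~$A$ is the set of decided edges, the right side
of~\eqref{viaS} is at most~$q \Delta$ by data processing.  In the chain rule, each
remaining edge of~$F$ adds at most $-\log \min(\ph, 1 - p)$.  This gives~\eqref{cost2}.
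\end{proof}

\begin{remark}
The undecided edges need separate treatment in~\eqref{cost2}.  When two large clusters
meet along a wall, a single comparison of colors determines~$S_e$ for all the edges of
the wall, and Lemma~\ref{erasure} does not apply to them jointly.  The
bound~\eqref{cost1} is not affected by this dependence, and we use it next to show that
undecided edges are few.
\end{remark}

\subsection{Coalescence and the entropy inequality}

Let $T := rm$, and let $F_1, \ldots, F_T$ run~$r$ times through the list of classes.
Draw $X_T \sim \rho$, and obtain~$X_{t-1}$ from~$X_t$ by resampling the edges of~$F_t$
from their conditional law under~$\rho$.  Each step is reversible for~$\rho$.  So every
$X_t$ has law~$\rho$, and in forward time~$X_t$ arises from~$X_{t-1}$ by the same
resampling.  Impute $U_t$ from~$X_t(F_t)$ with the thresholds~\eqref{thetadef}, and
let~$Q$ be the law of $U = (U_1, \ldots, U_T)$.

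Let $Y_0 \sim \pi$ be independent of $(X, U)$.  Obtain~$Y_t$ from~$Y_{t-1}$ by updating
the edges of~$F_t$ one at a time, with thresholds~$\theta^\pi$ and driving
variables~$U_t$.  If~$U$ had law~$\Leb$, then~$Y_T$ would have law~$\pi$.  By data
processing,
\begin{equation}
\label{Ybound}
D(\Lc(Y_T) \| \pi) \leq D(Q \| \Leb).
\end{equation}

For each edge~$f$, the variables~$U$ drive~$r$ sweeps of the bounding processes of
$\Lambda = \Lambda_r(f)$.  By~\eqref{between} and~\eqref{nested}, both~$X$ and~$Y$
satisfy~\eqref{squeeze}.  Let~$B_f$ be the event that
$\theta^1_\Lambda(f, W^1) > \theta^0_\Lambda(f, W^0)$ just before the last update of~$f$.
Off~$B_f$ we have $X_T(f) = Y_T(f)$, and~$f$ is $r$-decided in the configuration of~$X$
just before that update.  Since this configuration has law~$\rho$,
\begin{equation}
\label{twouses}
P(X_T(f) \neq Y_T(f)) \leq Q(B_f), \qquad
\rho(\mbox{$f$ is not $r$-decided}) \leq Q(B_f).
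\end{equation}

Under~$\Leb$, the bounding processes end in disagreement at~$f$ with probability
$(p - \ph) \Leb(B_f)$.  So $\Leb(B_f) \leq C e^{-cr}$ by Lemma~\ref{MOlemma}.  The
event~$B_f$ depends only on the driving variables of edges in~$\Lambda_r(f)$.  By
Lemma~\ref{implemma}, these have relative entropy at most
$r \sum_{e \in \Lambda_r(f)} \kappa(e)$.  Each edge lies in at most $C r^d$ of the boxes,
and $\sum_{e \in E} \kappa(e) \leq m q \Delta$ by~\eqref{cost1}.  Hence \eqref{rare} gives
\begin{equation}
\label{Gamma}
\Gamma := \sum_f Q(B_f) \leq C N e^{-cr} + C r^{2d+1} \Delta.
\end{equation}
A second application of Lemma~\ref{implemma}, now with~\eqref{cost2}
and~\eqref{twouses}, gives
\begin{equation}
\label{Qbound}
D(Q \| \Leb) \leq r m q \Delta + C r \Gamma.
\end{equation}

It remains to pass from~$Y_T$ to~$X_T$.  With~$H$ denoting Shannon entropy,
$$
D(\rho \| \pi) - D(\Lc(Y_T) \| \pi) = H(Y_T) - H(X_T) +
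\EE \log \frac{\pi(Y_T)}{\pi(X_T)}.
$$
Changing one edge changes $\log \pi$ by a bounded amount, so the last term is at
most~$C \Gamma$.  A bit of mean~$\delta$ has entropy at most
$r \delta + \log(1 + e^{-r})$.  Therefore
$$
H(Y_T) - H(X_T) \leq \sum_f H\bigl(1\{X_T(f) \neq Y_T(f)\}\bigr) \leq
r \Gamma + N e^{-r}.
$$
We combine these bounds with \eqref{Ybound}, \eqref{Gamma}, and~\eqref{Qbound}, and
remove the assumption of full support by continuity.  The outcome is

\begin{proposition}
\label{mainprop}
Assume \eqref{wsm}.  For every law~$\rho$ on $\{0,1\}^E$ and every integer~$r$ with
$2 \leq r \leq n/2 - 1$,
$$
D(\rho \| \pi) \leq C r^{2d+2} \Delta(\rho) + C N e^{-cr}.
$$
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{swthm}]
We may suppose~$n$ is large.  Take~$r$ of order $\log n$ such that the additive error in
Proposition~\ref{mainprop} is at most~$1/N$.  Let~$D_t$ be the relative entropy of the
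$t$th edge configuration produced by SW.  From any start,
$D_1 \leq -\log \min \pi \leq C N$.  By~\eqref{loss},
$$
D_{t+1} - \frac{1}{N} \leq \Bigl(1 - \frac{1}{C r^{2d+2}}\Bigr)
\Bigl(D_t - \frac{1}{N}\Bigr).
$$
So $D_t \leq 2/N$ after $C (\log n)^{2d+3}$ steps.  By data processing the same bound
holds for the spins, and Pinsker's inequality completes the proof.
\end{proof}

\section{Local coalescence in the high-temperature phase}
\label{high}

In this section $\beta < \beta_c$.  We will fix constants~$s$ and~$\ell$, in that order,
and we assume $n \geq \ell$.  The finitely many smaller tori are covered by the following
observation, which we will also apply to blocks.

Consider a positive measure on a finite set, and finitely many conditional resampling
operations, indexed by~$i$, that together are irreducible.  Then, for finite constants
$C', C''$ and all $f \geq 0$,
\begin{equation}
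\label{finite}
\Ent f \leq C' \Var \sqrt{f} \leq C'' \sum_i \EE \Var_i \sqrt{f} \leq
C'' \sum_i \EE \Ent_i f.
\end{equation}
The first inequality holds on any finite space, the second is the existence of a
spectral gap, and the third is the Hellinger bound.

\subsection{A local transition rule}

The heat-bath rule for~$\pi$ may have to inspect the whole torus.  On~$\Omega$ we can
use the colors in place of distant connections.

The \emph{edge move\/} at $e = xy$ resamples, from their conditional law under~$\nu$, the
bit~$\omega_e$ and the colors of the interior vertices of~$\Lambda_{4s}(e)$.  Counting
compatible colorings shows that~$e$ becomes open with probability
\begin{equation}
\label{localrule}
\begin{cases}
\theta^\pi(e, \omega) & \mbox{if $e$ is $4s$-decided,} \\
p\, 1\{\sigma_x = \sigma_y\} & \mbox{otherwise.}
\end{cases}
\end{equation}
We realize this with one uniform driving variable.  We then attach fresh independent
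colors to the vertices of the box, and give each cluster contained in the interior the
color attached to its first vertex (in a fixed order).  Every other vertex of the box has
the color of a boundary vertex to which it is joined.  The \emph{color move\/} at~$e$
performs only this recoloring.  Both moves are reversible for~$\nu$, and they read and
write only coordinates in~$\Lambda_{4s}(e)$.

Partition~$E$ into at most $C s^d$ classes, within each of which the boxes
$\Lambda_{4s}(e)$ are vertex-disjoint, and order the edges class by class.  A
\emph{round\/} consists of~$2s$ sweeps of edge moves followed by one sweep of color
moves.

\begin{lemma}
\label{coalesce}
Fix an edge~$g$.  With probability at least $1 - C e^{-cs}$, the values of~$\omega_g$ and
of the color at the base of~$g$ at the end of a round are the same for all initial states
in~$\Omega$.  This remains true if any moves at edges outside~$\Lambda_{4s}(g)$ are
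omitted.
\end{lemma}

\begin{proof}
Let $f \in \Lambda_{2s}(g)$.  For $e \in \Lambda_{2s}(f)$ we have
$\Lambda_{2s}(f) \subseteq \Lambda_{4s}(e)$.  So the threshold~\eqref{localrule} is at
most $\theta^1_{\Lambda_{4s}(e)} \leq \theta^1_{\Lambda_{2s}(f)}$, and every trajectory
stays below the upper process~$W^1$ of~$\Lambda_{2s}(f)$.

Let~$E_f$ be the event that, at some moment between the ends of sweeps $s$ and~$2s$,
this~$W^1$ joins an endpoint of~$f$ to~$\partial \Lambda_s(f)$.  At any one such moment,
$W^1$ agrees on~$\Lambda_s(f)$ with a stationary wired chain on~$\Lambda_{2s}(f)$, except
with probability $d (3s)^d a(s, s)$.  There are at most $C s^{d+1}$ moments to consider.
Lemma~\ref{MOlemma}, \eqref{sharp}, and comparison of boundary conditions give
$P(E_f) \leq C e^{-cs}$.

Suppose that none of the events~$E_f$, $f \in \Lambda_{2s}(g)$, occurs.  Then in every
trajectory the edges of~$\Lambda_{2s}(g)$ are $4s$-decided throughout sweeps
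$s + 1, \ldots, 2s$, and so are updated with the thresholds~$\theta^\pi$.  For each
$f \in \Lambda_s(g)$, start the bounding processes of~$\Lambda_s(f)$ afresh after
sweep~$s$.  By Lemma~\ref{MOlemma}, outside a further event of probability $C e^{-cs}$,
each of these pairs agrees at its edge~$f$ after sweep~$2s$.  By~\eqref{squeeze}, all
trajectories then have the same edges in~$\Lambda_s(g)$.

Since~$E_g$ fails, the base of~$g$ now has the same cluster in all trajectories, and this
cluster lies in the interior of~$\Lambda_s(g)$.  The color move at~$g$ gives it a common
fresh color.  Each later color move either leaves it alone or recolors it identically in
all trajectories.  The argument has required no move outside~$\Lambda_{4s}(g)$ to be
performed.
\end{proof}

Next we confine the round to blocks.  Cut $\ZZ/n\ZZ$ into intervals of between $\ell$
and~$2\ell$ vertices, and delete the last vertex of each.  For $z \in V$, the
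\emph{$z$-blocks\/} are the $d$-fold products of the resulting intervals, translated
by~$z$.  The coordinates of a block are its colors and its internal edges.  No edge joins
two blocks, so under~$\nu$ the blocks are independent given all the other coordinates.

Let~$K_z$ be the kernel of a round in which the moves at~$e$ are performed only if
$\Lambda_{4s}(e)$ lies in a $z$-block.  It preserves~$\nu$.  Its time-reversal~$\Kt_z$
performs the same moves in the opposite order.

Call two states of~$\Omega$ \emph{adjacent\/} if they differ in one coordinate, and let
$\Lip \varphi$ be the largest change of a function~$\varphi$ between adjacent states.
States differing in~$k$ coordinates are joined by a path of at most $(4d + 1) k$
adjacencies:\ close the edges involved, change the colors, and reopen.

Run a round, forward or backward, from two adjacent states with the same randomness.
Each class of moves spreads the disagreement by at most~$8s$.  So it stays within
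distance $R \leq C s^{d+2}$ of its origin, and the final states are joined by a path of at
most $A \leq C s^{d(d+2)}$ adjacencies.  For the backward round this gives
\begin{equation}
\label{backward}
\Lip \log \Kt_z e^{\varphi} \leq A \Lip \varphi.
\end{equation}

For the forward round, let~$z$ be uniform on~$V$, and write $\ave_z$ for the average
over~$z$.  Except with probability $C (R + s) / \ell$, everything within distance
$R + 8s + 2$ of the initial disagreement lies in one block.  In that case
Lemma~\ref{coalesce} applies to every coordinate at which the final states could differ.
So they differ with probability at most
$$
\delta := C R^d e^{-cs} + C (R + s) / \ell,
$$
and for any functions~$\varphi_z$ we have
\begin{equation}
\label{forward}
\Lip\bigl(\ave_z K_z \varphi_z\bigr) \leq A \delta \max_z \Lip \varphi_z.
\end{equation}
Choose~$s$ and then~$\ell$ so large that $2 A^2 \delta < 1$.

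\subsection{One round backward, one round forward}

The next proof is the Lipschitz contraction argument of~\cite{CMS,CS}, written as an
iteration.

\begin{lemma}
\label{contract}
Every law~$\lambda$ on~$\Omega$ satisfies
$\ave_z D(\lambda K_z \| \nu) \leq \frac12 D(\lambda \| \nu)$.
\end{lemma}

\begin{proof}
Let $J(\lambda)$ be the left side minus the right side.  By continuity we may assume
that $h := d\lambda / d\nu$ is positive.  The density of~$\lambda K_z$ is~$\Kt_z h$.  Put
$$
\Psi := \ave_z K_z \log \Kt_z h.
$$
Since $D(\lambda' K_z \| \lambda K_z) \geq 0$, every law~$\lambda'$ satisfies
$$
J(\lambda') \geq \lambda'(\Psi) - \tfrac12 D(\lambda' \| \nu),
$$
with equality for $\lambda' = \lambda$.  The right side is maximized by the
law~$\lambda'$ whose density~$h'$ is proportional to~$e^{2\Psi}$.  For this law,
$J(\lambda') \geq J(\lambda)$.  By~\eqref{backward} and~\eqref{forward},
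$\Lip \log h' \leq 2 A^2 \delta \Lip \log h$.  Iterating $\lambda \mapsto \lambda'$
therefore produces laws that converge to~$\nu$ and along which~$J$ does not decrease.
Hence $J(\lambda) \leq J(\nu) = 0$.
\end{proof}

Let $\lambda^z$ and~$\nu^z$ be the marginals on the coordinates outside the $z$-blocks.
The kernel~$K_z$ does not change these coordinates, so data processing gives
\begin{equation}
\label{outside}
\ave_z D(\lambda^z \| \nu^z) \leq \tfrac12 D(\lambda \| \nu).
\end{equation}
What remains is tensorization, as in Caputo and Parisi~\cite{CP} and in~\cite{BCPSV}.

\begin{proof}[Proof of Theorem~\ref{highthm}]
Let $\mu(f) = 1$, and apply~\eqref{outside} to the law~$\lambda$ with density~$f(\sigma)$.
Discarding the edge coordinates on the left and using the chain rule, we find
$$
\Ent_\mu f \leq 2 \ave_z \mu(\Ent_{V_z} f),
$$
where~$V_z$ is the union of the $z$-blocks and $\Ent_{V_z}$ is taken given the spins
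outside~$V_z$.  Given those spins the blocks are independent under~$\mu$, so
$\mu(\Ent_{V_z} f) \leq \sum_B \mu(\Ent_B f)$, the sum being over the $z$-blocks.  Up to
translation, the number of possible blocks and boundary conditions is bounded
independently of~$n$.  Thus \eqref{finite} gives
$\mu(\Ent_B f) \leq C \sum_{v \in B} \mu(\Ent_v f)$, and \eqref{at} follows.

By~\eqref{at} and convexity, a Glauber step multiplies relative entropy by at most
$1 - 1/(C n^d)$.  The initial relative entropy is at most~$C n^d$, so Pinsker's
inequality gives mixing time at most $C n^d \log n$.

For SW, fix~$z$ and condition on the coordinates outside the $z$-blocks.  For a
collection~$W$ of the remaining coordinates, write~$D[W]$ for the relative entropy of its
conditional law under~$\lambda$ with respect to its conditional law under~$\nu$.  Within
one block~$B$, resampling the edges and resampling the colors are together irreducible,
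since one can pass through the state with all internal edges closed.  So
by~\eqref{finite} and the chain rule, any law on the block satisfies
$$
D[\sigma_B] + D[\omega_B] \leq (2 - c)\, D[\sigma_B, \omega_B].
$$
This inequality passes to the union of the blocks with the same~$c$.  Indeed, expand each
term on the left by the chain rule over blocks.  By convexity, each summand only
increases if we condition on both the colors and the edges of the earlier blocks.  Now
apply the one-block inequality and sum.

Rearranging, and using the subscripts ``in'' and ``out'' for the blocks and their
complement, we get
\begin{multline*}
c\, \bigl(D(\lambda \| \nu) - D(\lambda^z \| \nu^z)\bigr) \leq
\EE_\lambda D\bigl(\lambda(\omega_{\rm in} \mid \sigma, \omega_{\rm out}) \,\big\|\,
\nu(\omega_{\rm in} \mid \sigma, \omega_{\rm out})\bigr) \\
+ \EE_\lambda D\bigl(\lambda(\sigma_{\rm in} \mid \omega, \sigma_{\rm out}) \,\big\|\,
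\nu(\sigma_{\rm in} \mid \omega, \sigma_{\rm out})\bigr).
\end{multline*}
For $\lambda = \rhoh$ the first term on the right is at most~$\Delta(\rho)$ and the
second vanishes.  Averaging over~$z$ and using~\eqref{outside}, we conclude that
$D(\rho \| \pi) \leq C \Delta(\rho)$.  By~\eqref{loss}, SW contracts relative entropy by
a constant factor at each step, and so mixes in $C \log n$ steps.
\end{proof}

\section{The two arguments:\ comparison and limitations}
\label{compare}

Both proofs run a chain backward and then rely on coalescence going forward, detected by
the bounding processes of Section~\ref{bounding}.  They ask for different things.
\medskip

\emph{Advantage of imputation:\/}\ Construction~\ref{constr} needs only that coalescence
can be \emph{detected\/} locally.  The backward chain is built from an arbitrary
law~$\rho$ and has no locality at all, and the forward rule has unbounded range.  This is
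what allows us to treat the ordered phase, where SW recolors clusters of macroscopic
size.  In contrast, \eqref{backward} needs a rule of bounded range, and our rule
coalesces because clusters are small.
\medskip

\emph{Cost of imputation:\/}\ The construction pays for every edge at which coalescence
fails, even when $\rho = \pi$.  This is the source of the additive error in
Proposition~\ref{mainprop}, which forces~$r$ to be of order $\log n$ and produces the
extra logarithms in Theorem~\ref{swthm}.

\begin{remark}
(a)~For $q \geq 3$, $d \geq 3$, and $\beta > \beta_c$, Theorem~\ref{swthm} is conditional
on~\eqref{wsm}, which we do not establish.

(b)~Our results concern periodic boundary conditions.  We make no claim of uniformity
over all boundary conditions; for~\eqref{at}, such uniformity would amount to strong
spatial mixing~\cite{SZ}.

(c)~For $\beta < \beta_c$ the torus measures converge to the unique Potts measure
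on~$\ZZ^d$.  Letting $n \to \infty$ in~\eqref{at} with~$f$ local shows that this measure
also satisfies a logarithmic Sobolev inequality.
\end{remark}

\end{document}
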